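\documentclass[reqno]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Cov}{{\mathcal C}}
\newcommand{\Rad}{{\rm Rad}}
\newcommand{\LPR}{{\rm LPR}}
\newcommand{\Ga}{{\rm G}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\m}{{\mathbf m}}

\begin{document}

\title{The Littlewood-Paley-Rubio de Francia property:\\
a martingale characterisation and\\ independence of the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper characterises the Banach spaces in which Rubio de Francia's inequality holds for well-distributed intervals. They are the UMD spaces whose Gaussian covariances obey Garsia's lemma on increasing processes. It follows that this inequality does not depend on $2<p<\infty$, and that the full property $\LPR_p$ does not depend on $2<p<\infty$ in spaces with Pisier's property $(\alpha)$. For the Walsh system and all other Vilenkin systems, the paper characterises the full property in arbitrary Banach spaces and shows that it depends neither on $2<p<\infty$ nor on the system.
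\end{abstract}

\section{Introduction}

Throughout, $X$ is a complex Banach space. For an interval $I\subseteq\R$ we write $S_I$ for the Fourier multiplier with symbol $\chi_I$, and $2I$ for the concentric interval of twice the length. A theorem of Rubio de Francia \cite{RdF} asserts that
$$
\Big\|\Big(\sum_j|S_{I_j}f|^2\Big)^{1/2}\Big\|_{L^p(\R)}\le c_p\,\|f\|_{L^p(\R)},\qquad 2\le p<\infty,
$$
whenever the intervals $I_j$ are pairwise disjoint.

For $X$-valued functions the square function is replaced by a random sum. Let $(\e_j)$ be a Rademacher sequence and let $\Rad(X)$ be the closed span of the functions $\e_jx$, $x\in X$, in $L^2([0,1];X)$. Kahane's inequalities and the contraction principle will be used without comment; for these and for UMD spaces see \cite{HNVW}. In the terminology of \cite{BGT}, $X$ has the \emph{$\LPR_p$ property} if
\begin{equation}\label{LPR}
\Big\|\sum_j\e_jS_{I_j}f\Big\|_{L^p(\R;\Rad(X))}\le c\,\|f\|_{L^p(\R;X)}
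\end{equation}
for all $f$ and all finite families of pairwise disjoint bounded intervals.

There are two basic questions about this property, both raised in \cite{HTY,PSX}: which spaces have it, and does it depend on $p$? For intervals of equal length they were answered by Hyt\"onen, Torrea and Yakubovich \cite{HTY}. In that case \eqref{LPR} holds if and only if $X$ is UMD and of type $2$. For arbitrary intervals, Potapov, Sukochev and Xu \cite{PSX} proved that a Banach lattice with UMD $2$-concavification has $\LPR_p$ for $2<p<\infty$, and that in every Banach space $\LPR_q$ implies $\LPR_p$ for $p\ge q$. We know of no earlier theorem which lowers the exponent. The obstacle is that a Calder\'on-Zygmund decomposition of $f$ would have to preserve unboundedly many Fourier coefficients on each exceptional interval.

We shall approach both questions through a property of $X$ in which no Fourier transform occurs. Garsia's lemma \cite{Ga} says that if $(a_k)$ is a nonnegative adapted sequence and $g\ge0$, then
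$$
\E_k\sum_{l\ge k}a_l\le\E_kg\ \text{ for all }k\qquad\Longrightarrow\qquad
\Big\|\sum_ka_k\Big\|_r\le r\,\|g\|_r,\quad 1\le r<\infty .
$$
We say that $X$ has property $\Ga_r$ if this remains true, with some constant, when the values of $a_k$ and $g$ are covariances of $X$-valued Gaussian vectors. The cone of covariances plays, for a general space, the part which the $2$-concavification plays for a lattice.

Call a family $(I_j)$ \emph{separated} if the intervals $2I_j$ are pairwise disjoint. The well-distributed families of \cite{PSX}, in which each $2I_j$ meets at most $d$ others, are unions of $d+1$ separated ones. Our main result (Theorem~\ref{main}) is that, for every Banach space,
$$
\eqref{LPR}\text{ holds for separated families}\quad\Longleftrightarrow\quad X\text{ is UMD and has }\Ga_{p/2}.
$$
The right-hand side is stable under stopping times and is therefore independent of $2<p<\infty$. The heart of the matter is the necessity of $\Ga_{p/2}$. We prove it by showing that \emph{every} pair $(g,\sum_k a_k)$ as above can be reproduced approximately by Walsh polynomials and their square functions. The construction uses affine copies of one binary cube inside a larger, randomly coloured one.

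Recall that $X$ has Pisier's \emph{property $(\alpha)$} \cite{Pi} if
\begin{equation}\label{alpha}
\E\Big\|\sum_{j,k}\e_j\e'_kx_{jk}\Big\|\sim\E\Big\|\sum_{j,k}\e_{jk}x_{jk}\Big\|
\end{equation}
for independent Rademacher families $(\e_j)$, $(\e_k')$, $(\e_{jk})$. Every subspace of a lattice of finite cotype has $(\alpha)$, and this covers the published examples of $\LPR_p$ spaces (cf.\ \cite{DLV}). We shall show that in a space with $(\alpha)$ the same characterisation holds for arbitrary intervals, so that $\LPR_q$ for one $q$ implies $\LPR_p$ for all $2<p<\infty$ (Theorem~\ref{line}). We have not been able to remove $(\alpha)$ from this last statement.

For the Walsh and Vilenkin systems no additional hypothesis is needed. The scalar inequality is due to Osipov \cite{Os} for the Walsh system and to Tselishchev \cite{Ts2} in general, and the two theorems of \cite{PSX} were carried over to the Walsh system in \cite{Ts1}. Chen and Hong \cite{CH} recently studied intervals of equal length, showed that Schatten classes fail the Vilenkin inequality, and noted that the case of general systems and spaces remains largely open. We shall prove that, for any Vilenkin system, the inequality holds in $X$ if and only if $X$ is UMD and has $(\alpha)$ and $\Ga_{p/2}$ (Theorem~\ref{vilenkin}). This answers both questions for these systems.

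\section{Covariances and the Garsia property}

For $x\in X$ let $[x]$ be the function $\ell\mapsto|\ell(x)|^2$ on $X^*$. The finite sums $a=\sum_i[x_i]$ are called \emph{covariances}. They form a cone $\Cov(X)$, which we order pointwise. All our functions take values in a finite-dimensional subspace $E\subseteq X$ or in $\Cov(E)$. By density this is no restriction in \eqref{LPR}. The constants $c$, $K$ never depend on $E$. Once a basis of $E$ is fixed, $[x]$ is the matrix $xx^*$ and $\Cov(E)$ is the cone of positive semidefinite matrices.

Let $(\gamma_i)$ be independent standard complex Gaussian variables. For $a=\sum_i[x_i]$ the law of $Z_a=\sum_i\gamma_ix_i$ depends only on $a$, and we put
$$
\|a\|_\Cov=\E\|Z_a\|^2 .
$$
This is the square of the Gaussian characteristic used by Yaroslavtsev \cite{Ya}. It is positively homogeneous, increasing, and continuous on each $\Cov(E)$. Moreover $\|[x]\|_\Cov=\|x\|^2$ and $\|a+b\|_\Cov^{1/2}\le\|a\|_\Cov^{1/2}+\|b\|_\Cov^{1/2}$. For a $\Cov(E)$-valued function $a$ we write $\|a\|_r$ for the $L^r$-norm of $\|a\|_\Cov$. A UMD space has finite cotype, so its Gaussian and Rademacher sums are comparable. In such a space
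\begin{equation}\label{RadGauss}
\Big\|\sum_j\e_jf_j\Big\|^2_{L^p(\Rad(X))}\sim\Big\|\sum_j[f_j]\Big\|_{p/2}.
\end{equation}

\begin{defi}
Let $1\le r<\infty$. The space $X$ has the \emph{Garsia property} $\Ga_r$ if there is a constant $K$ for which the following holds. Let $(\F_k)_{k=0}^n$ be a filtration on a probability space, with conditional expectations $\E_k$. Let $a_0,\dots,a_n,g$ be bounded random variables with values in some $\Cov(E)$, such that $a_k$ is $\F_k$-measurable and
\begin{equation}\label{hyp}
\E_k\sum_{l\ge k}a_l\le\E_kg,\qquad 0\le k\le n .
\end{equation}
Then $\|\sum_ka_k\|_r\le K\|g\|_r$.
\end{defi}

The property contains a form of Jensen's inequality:
\begin{equation}\label{Jensen}
\|\E g\|_\Cov\le K\,\E\|g\|_\Cov .
\end{equation}
Indeed, given nonzero covariances $c_i$, put $\Sigma=\sum_i\|c_i\|_\Cov$ and let $g$ take the value $\Sigma c_i/\|c_i\|_\Cov$ with probability $\|c_i\|_\Cov/\Sigma$. The definition with $n=0$, trivial $\F_0$ and $a_0=\E g$ gives $\|\sum_ic_i\|_\Cov\le K\Sigma$. This proves \eqref{Jensen} for simple functions, and the general case follows by continuity. In particular $\Ga_r$ implies type $2$.

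It will be enough to test $\Ga_r$ on processes with small steps. Let $0<\kappa\le1/2$. A \emph{$\kappa$-walk} in $E$ is a sequence $(N_t,A_t)_{t=0}^T$ of pairs of $\Cov(E)$-valued functions of $(\theta_1,\dots,\theta_t)\in\{\pm1\}^t$ such that $N_0$ is positive definite, $A_0=0$, and
$$
N_{t+1}=N_t+b_t+\theta_{t+1}H_t,\qquad A_{t+1}=A_t+b_t .
$$
Here $b_t$ and $H_t$ are Hermitian matrices depending on $\theta_1,\dots,\theta_t$, with $b_t\ge0$ and $-\kappa N_t\le H_t\le\kappa N_t$. The signs $\theta_t$ are independent and fair. Every $N_t$ is positive definite.

\begin{lem}\label{walks}
The following are equivalent.
\begin{enumerate}[\rm i)]
\item $X$ has $\Ga_r$.
\item The defining inequality of $\Ga_r$ holds, uniformly in $n$, for the coordinate filtration of $\{\pm1\}^n$.
\item There is $K$ such that every finite-dimensional $E\subseteq X$ admits a $\kappa$ for which all $\kappa$-walks in $E$ satisfy $\|A_T\|_r\le K\|N_T\|_r$.
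\end{enumerate}
\end{lem}

\begin{proof}
Clearly i) implies ii). A walk satisfies $\E_tN_T=N_t+\E_t\sum_{t\le l<T}b_l$, so ii) implies iii).

Assume iii), and let $a_k,g$ satisfy \eqref{hyp}. Inserting a $\sigma$-algebra in the filtration, together with a zero term in $(a_k)$, preserves \eqref{hyp}. So we may assume that $\F_0$ is trivial, $g$ is $\F_n$-measurable and $a_n=0$. If $\mathcal G_k\subseteq\F_k$ is a filtration of finite $\sigma$-algebras, then $\E(a_k|\mathcal G_k)$ and $\E(g|\mathcal G_n)$ satisfy \eqref{hyp} for $(\mathcal G_k)$, and they can be made uniformly close to $a_k$ and $g$. We may thus assume that $\F_n$ is finite. After further insertions, each atom of $\F_k$ contains at most two atoms of $\F_{k+1}$.

Fix $\eta>0$ and put $R_k=\eta\,{\rm Id}+\E_k(g-\sum_{l\ge k}a_l)$. Then
$$
R_k\ge\eta\,{\rm Id},\qquad R_k+a_k=\E_kR_{k+1},\qquad R_n=\eta\,{\rm Id}+g .
$$
We simulate the process $(R_k,\sum_{l<k}a_l)$ by a walk starting at $(R_0,0)$. Suppose that the simulation has reached an atom $Q$ of $\F_k$. One step with $b=a_k$ and $H=0$ leads to $N=sR'+(1-s)R''$. Here $R',R''$ are the values of $R_{k+1}$ on the atoms $Q',Q''\subseteq Q$ and $s=\PP(Q'|Q)$; if $Q$ does not split, nothing more is needed. Now let $s$ move by fair steps $\pm\min(\delta,s,1-s)$, with $b=0$. Since $N\ge\eta\,{\rm Id}$ on the whole segment, these steps are admissible when $\delta$ is small. Almost surely $s$ reaches $0$ or $1$ in finite time, and it reaches $1$ with probability $\PP(Q'|Q)$. We then continue from $Q''$ or $Q'$ respectively.

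This gives a bounded $\kappa$-walk of infinite length which is almost surely eventually constant. Its limit has the law of $(\eta\,{\rm Id}+g,\sum_ka_k)$. Apply iii), let $T\to\infty$, and then let $\eta\to0$.
\end{proof}

\begin{lem}\label{extrap}
If $X$ has $\Ga_r$ for some $1\le r<\infty$, then it has $\Ga_s$ for all $1<s<\infty$.
\end{lem}

\begin{proof}
We use the good-$\lambda$ method (see \cite{Bu}). By Lemma~\ref{walks} we may work on $\{\pm1\}^n$. Let \eqref{hyp} hold and put $A=\sum_ka_k$, $g_k=\E_kg$, $h_k=\E_k\|g\|_\Cov$. For $\lambda,\delta>0$ define
$$
\sigma=\min\Big\{k:\Big\|\sum_{l\le k}a_l\Big\|_\Cov>\lambda\Big\},\qquad
\tau=\min\{k:h_k>\delta\lambda\},
$$
where $\min\emptyset=\infty$. Let
$$
a_k'=a_k\chi_{\{\sigma\le k<\tau\}},\qquad g'=g_{\tau\wedge n}\,\chi_{\{\sigma<\tau\}} .
$$
These again satisfy \eqref{hyp}. On $\{k\ge\tau\}$ the left-hand side vanishes. On $\{\sigma\le k<\tau\}$ we have $\E_kg'=\E_kg$. On $\{k<\sigma\}$ we use the two previous cases at time $j$ on each set $\{\sigma=j\}$, $j>k$, apply $\E_k$ and sum over $j$.

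Since $h_k\le2h_{k-1}$, inequality \eqref{Jensen} gives $\|g'\|_\Cov\le2K\delta\lambda\,\chi_{\{\|A\|_\Cov>\lambda\}}$. If $\|A\|_\Cov>4\lambda$ and $\tau=\infty$, then $\|\sum_ka'_k\|_\Cov>\lambda$. Hence $\Ga_r$ and Chebyshev's inequality yield
$$
\PP(\|A\|_\Cov>4\lambda)\le(2K^2\delta)^r\,\PP(\|A\|_\Cov>\lambda)+\PP(\max_kh_k>\delta\lambda).
$$
Choose $\delta$ with $(2K^2\delta)^r=4^{-s}/2$, integrate against $\lambda^{s-1}d\lambda$, and use Doob's maximal inequality.
\end{proof}

\section{LPR-estimate for separated intervals}

\begin{thm}\label{main}
Let $X$ be a Banach space and $2\le p<\infty$. The following are equivalent.
\begin{enumerate}[\rm i)]
\item Estimate \eqref{LPR} holds uniformly for separated families.
\item $X$ is UMD and has $\Ga_{p/2}$.
\item For every $d$, estimate \eqref{LPR} holds uniformly for families with $\sum_j\chi_{2I_j}\le d$.
\end{enumerate}
If these conditions hold for one $2\le p<\infty$, they hold for all $2<p<\infty$.
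\end{thm}

The last assertion follows from the equivalence and Lemma~\ref{extrap}, and iii) obviously implies i). The other two implications are proved in several steps. From now on $r=p/2$.

\paragraph{Sufficiency of the Garsia property.}
Assume ii). Let $f$ be an $E$-valued Schwartz function and let $\sum_j\chi_{2I_j}\le d$. After a dilation, $1\le|I_j|<2^{n+1}$ for all $j$. Fix a Schwartz function $\psi$ with $\chi_{[-1/2,1/2]}\le\hat\psi\le\chi_{[-1,1]}$. For an interval $I$ with centre $c_I$ let $\psi_I(t)=|I|e^{2\pi\ii c_It}\psi(|I|t)$, and put
$$
b_k=\sum_{2^k\le|I_j|<2^{k+1}}[\psi_{I_j}*f],\qquad0\le k\le n .
$$
We have $S_If=S_I(\psi_I*f)$, and the operators $S_I$ are $R$-bounded on $L^p(\R;X)$ because $X$ is UMD (see \cite{CPSW,HNVW}). By \eqref{RadGauss} it suffices to prove that $\|\sum_kb_k\|_r\le c\|f\|_p^2$.

Let $P_y(t)=y/(\pi(t^2+y^2))$ and $y_k=2^{-k}$. We claim that, in the order of $\Cov(E)$,
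\begin{equation}\label{Poisson}
P_{y_k}*\sum_{l\ge k}b_l\le cd\,P_{y_k}*[f]\qquad\text{and}\qquad b_k\le c\,P_{2y_k}*b_k .
\end{equation}
Both are statements about the scalar functions $u=\ell\circ f$, $\ell\in X^*$. By translation it is enough to check the first at the origin. Put $y=y_k$, $v(t)=u(t)/(t+\ii y)$ and $\varphi_I(t)=t\psi_I(t)$. Then
$$
\psi_I*u(t)=(t+\ii y)\,\psi_I*v(t)-\varphi_I*v(t),
$$
and $|\hat\varphi_I|\le cy\chi_{2I}$ when $|I|\ge1/y$. By Plancherel's theorem,
$$
\sum_{|I_j|\ge1/y}\int\frac{|\psi_{I_j}*u(t)|^2}{t^2+y^2}\,dt\le cd\,\|v\|_2^2=cd\int\frac{|u(t)|^2}{t^2+y^2}\,dt ,
$$
as required. The second follows from the Cauchy-Schwarz inequality, because $\psi_I=\psi_{2I}*\psi_I$ and $|\psi_{2I}|\le cP_{2y_k}$ for $2^k\le|I|<2^{k+1}$.

Put $y_{n+1}=0$. Let $\xi_0,\dots,\xi_n$ be independent, $\xi_k$ having density $P_{y_k-y_{k+1}}$, and let $\F_k=\sigma(\xi_0,\dots,\xi_{k-1})$. For fixed $t\in\R$ set $t_k=t+\xi_0+\dots+\xi_{k-1}$. Then $\E_kh(t_{n+1})=(P_{y_k}*h)(t_k)$ for bounded $h$. By \eqref{Poisson}, the variables
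$$
a_k=\E_k\,b_k(t_{n+1}),\qquad g=cd\,[f(t_{n+1})]
$$
satisfy \eqref{hyp}. Applying $\Ga_r$ and integrating in $t$, we obtain
$$
\int_\R\E\Big\|\sum_k(P_{y_k}*b_k)(t_k)\Big\|_\Cov^r\,dt\le (cd)^r\,\|f\|_p^p .
$$
For fixed $(\xi_k)$ change the variable $t$ to $z=t_{n+1}$, so that $t_k=z-\xi_k-\dots-\xi_n$. For fixed $z$ the $k$-th term has expectation $(P_{2y_k}*b_k)(z)$. Now \eqref{Jensen} and the second part of \eqref{Poisson} give $\|\sum_kb_k\|_r\le cd\|f\|_p^2$. Thus ii) implies iii).

\paragraph{Passage to Walsh functions.}
In the rest of this section we assume i). Applied to single intervals, i) shows that the Hilbert transform is bounded on $L^p(\R;X)$, so $X$ is UMD \cite{Bo83}. We have to prove $\Ga_r$.

Let $G=G_1\times\dots\times G_n$ be a product of compact abelian groups, with characters indexed by $\nu=(\nu_1,\dots,\nu_n)$. A \emph{block} of level $k$ is a set of the form $\{\nu:\nu_l=\mu_l\text{ for }l\ge k\}$. The whole dual group counts as a block of level $n+1$. If each $G_l$ is $\T$ or $\Z_{m_l}$, we let $\nu_l$ range over $\Z$ or $\{0,\dots,m_l-1\}$. A \emph{cell} of level $k\le n$ is then a set
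\begin{equation}\label{cell}
C=\{\nu:\ \nu_k\in J,\ \ \nu_l=\mu_l\text{ for }l>k\},
\end{equation}
where $J$ is a finite interval of integers. We write $S_C$ for the Fourier projection onto $C$. For families $\B$ of pairwise disjoint blocks or cells we consider the estimate
\begin{equation}\label{block}
\Big\|\sum_{C\in\B}[S_CF]\Big\|_r\le c\,\|F\|_p^2,\qquad F\in L^p(G;E).
\end{equation}
The next lemma uses Bourgain's transference device from \cite{Bo83}.

\begin{lem}\label{torus}
Estimate \eqref{block} holds for blocks on $\T^n$, uniformly in $n$. If $X$ has $\LPR_p$, the same is true for cells.
\end{lem}

\begin{proof}
The block of level $n+1$ is trivial, and every other block is a cell. By monotone convergence and density we may assume that $\B$ is finite and $F$ is a polynomial. Let $D\ge1$ bound the moduli of all the integers which occur in the spectrum of $F$ and in the description of the cells. Put $M=100D$ and $\Lambda(\nu)=\sum_l\nu_lM^l$. To the cell \eqref{cell} attach the interval
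$$
I_C=\sum_{l>k}\mu_lM^l+M^k\big[\min J-\tfrac1{10},\ \max J+\tfrac1{10}\big].
$$
If $\nu\in C$ belongs to the spectrum of $F$, then $\Lambda(\nu)+[-1,1]\subseteq I_C$.

Let $C,C'$ be disjoint, and let $l$ be the largest index for which their sets of $l$-th coordinates are disjoint. After a common translation and division by $M^l$, the intervals $I_C$ and $I_{C'}$ lie within $1/5$ of the convex hulls of these two sets. For blocks this is true even of $2I_C$ and $2I_{C'}$. So the family $(I_C)$ is disjoint, and for blocks it is separated. Taking $C'=\{\nu\}$, we also see that $\Lambda(\nu)+[-1,1]$ misses $I_C$ if $\nu\notin C$ belongs to the spectrum of $F$.

For $z\in\T^n$ let $f_z(t)=\psi(t)F(z_1+Mt,\dots,z_n+M^nt)$. Then
$$
S_{I_C}f_z(t)=\psi(t)\,(S_CF)(z_1+Mt,\dots,z_n+M^nt).
$$
Apply \eqref{LPR} to $f_z$, raise to the power $p$, integrate in $z$, and use \eqref{RadGauss}.
\end{proof}

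Next let $f:\Z_2^n\to E$. Regard $f$ as a polynomial which is affine in each coordinate character $\zeta_l$. For a block $B$ of level $k$ we have $S_Bf=f_B(\zeta_1,\dots,\zeta_{k-1})\prod_{l\ge k}\zeta_l^{\mu_l}$. Let $\rho_l:G_l\to[-1,1]$ have mean zero and put $F=f(\rho_1,\dots,\rho_n)$. Attach to $B$ all blocks $\tilde B$ of level $k$ for $G$ whose prescribed coordinates are nonzero exactly where $\mu_l=1$. Disjoint $B$ give disjoint $\tilde B$, and by Parseval's identity
\begin{equation}\label{subst}
\sum_{\tilde B}[S_{\tilde B}F]=[f_B(\rho_1,\dots,\rho_{k-1})]\,\prod_{l\ge k}\|\rho_l\|_2^{2\mu_l}.
\end{equation}
Take $G_l=\T$ and $\rho_l(z)=\operatorname{sign}\cos2\pi z$. Lemma~\ref{torus} then shows that \emph{estimate \eqref{block} holds for blocks on $\Z_2^n$, uniformly in $n$}. We shall derive $\Ga_r$ from this fact alone.

\paragraph{Systems.}
A \emph{system} on $G=\Z_2^n$ is a finite family of functions $f_i:G\to E$, each equipped with a possibly empty family $\B_i$ of disjoint blocks. Its \emph{input} and \emph{output} are
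$$
N=\sum_i[f_i],\qquad A=\sum_i\sum_{B\in\B_i}[S_Bf_i].
$$
A system can be merged into one function as follows. Let
$$
\gamma^{(L)}=(2L)^{-1/2}\sum_{l=1}^L(\zeta_l+\ii\zeta_{L+l})\quad\text{on }\Z_2^{2L}.
$$
Let $Y$ be a product of copies of $\Z_2^{2L}$, one for each $i$, and put
\begin{equation}\label{merge}
F(x,y)=\sum_i\gamma^{(L)}(y_i)f_i(x)=\sum_{\xi\in Y}F_\xi(x)(-1)^{\xi\cdot y},\qquad(x,y)\in G\times Y .
\end{equation}
Each $i$ accounts for $2L$ coefficients $F_\xi$, which are unimodular multiples of $(2L)^{-1/2}f_i$. For these we put $\B_\xi=\B_i$, and for the other $\xi$ we put $\B_\xi=\emptyset$. Then
\begin{equation}\label{output}
\sum_\xi\sum_{B\in\B_\xi}[S_BF_\xi]=A .
\end{equation}
By the central limit theorem and Khintchine's inequality,
\begin{equation}\label{CLT}
\lim_{L\to\infty}\E_y\Phi(F(x,y))=\E\Phi(Z_{N(x)})
\end{equation}
for every continuous function $\Phi$ of polynomial growth on $E$. Apply \eqref{block} to $F$ and the blocks $B\times\{\xi\}$, $B\in\B_\xi$, and let $L\to\infty$. Since the moments of a Gaussian vector are comparable, every system satisfies
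\begin{equation}\label{system}
\|A\|_r\le K\|N\|_r .
\end{equation}

\paragraph{Two auxiliary lemmas.}
The first lemma obtains a small change of covariance by reweighting a Gaussian vector. The second implements any such reweighting by affine maps, which respect the Walsh structure.

\begin{lem}\label{tilt}
There is $0<\kappa\le1/2$, depending only on $\dim E$, with the following property. If $N$ is positive definite and $-\kappa N\le H\le\kappa N$, then $H=\E\,\phi(Z_N)[Z_N]$ for some continuous $\phi:E\to[-1,1]$.
\end{lem}

\begin{proof}
After a linear change of variables $N={\rm Id}$. Write $Z=Z_N$ and consider the linear map $\phi\mapsto\E\,\phi(Z)ZZ^*$ from bounded real continuous functions to Hermitian matrices. If a Hermitian matrix $S$ is orthogonal to its range, the choice $\phi(z)=\tanh\langle Sz,z\rangle$ shows that $S=0$. So the map is onto, and the image of the unit ball contains a neighbourhood of zero.
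\end{proof}

\begin{lem}\label{colour}
Let $U$ be a finite vector space over $\Z_2$, let $\phi:U\to[-1,1]$, and let $0<\eta<1$. There exist $W=\Z_2^m$, a function $\vartheta:W\to\{\pm1\}$ of mean zero, and weights $\omega(s)\ge0$ on the injective affine maps $s:U\to W$, such that for all $u\in U$ and $w\in W$
\begin{equation}\label{count}
|W|\sum_{s:\,s(u)=w}\omega(s)=\big(1+\vartheta(w)\phi(u)\big)\,\Theta(u,w),\qquad|\Theta(u,w)-1|\le\eta .
\end{equation}
In particular $\sum_s\omega(s)\ge1-\eta$.
\end{lem}

\begin{proof}
Fix $0\ne e\in W$ and choose $\vartheta$ uniformly at random subject to $\vartheta(w+e)=-\vartheta(w)$. It has mean zero and is determined by $|W|/2$ independent signs. Let $\mathcal S$ be the set of all affine maps $U\to W$, with the uniform probability. Call $s$ \emph{good} if $s(u)-s(u')\notin\{0,e\}$ whenever $u\ne u'$, and put
$$
\omega(s)=\frac{\chi_{\rm good}(s)}{|\mathcal S|}\prod_{u\in U}\big(1+\vartheta(s(u))\phi(u)\big).
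$$
The identity in \eqref{count} holds with
$$
\Theta(u,w)=\E_s\Big(\chi_{\rm good}(s)\prod_{u'\ne u}\big(1+\vartheta(s(u'))\phi(u')\big)\ \Big|\ s(u)=w\Big).
$$
Conditionally on $s(u)=w$, the linear part of $s$ is uniformly distributed. Hence $s(u')$ is uniform on $W$ for $u'\ne u$, and so is $s(u')-s(u'')$ for $u'\ne u''$.

For a good $s$ the signs $\vartheta(s(u'))$, $u'\in U$, are independent. Therefore $\E_\vartheta\Theta(u,w)$ is the conditional probability that $s$ is good, which lies between $1-|U|^2/|W|$ and $1$. Changing $\vartheta$ on one pair $\{w',w'+e\}$ affects the product only if some $s(u')$, $u'\neq u$, falls in this pair. So it changes $\Theta(u,w)$ by at most $C/|W|$, where $C=2^{|U|+1}|U|$. The bounded differences inequality \cite{McD} gives
$$
\PP_\vartheta\big(|\Theta(u,w)-\E_\vartheta\Theta(u,w)|>\eta/2\big)\le2\exp(-\eta^2|W|/C^2).
$$
There are only $|U||W|$ pairs $(u,w)$, so for large $m$ some $\vartheta$ satisfies \eqref{count} for all of them. The last assertion follows by averaging \eqref{count} over $w$.
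\end{proof}

\paragraph{Realisation of a walk.}
We now build a prescribed process out of many small reweightings. The idea of doing so is close in spirit to the decomposition of a quantum measurement into weak ones \cite{OB}.

\begin{lem}\label{realise}
Let $\kappa$ be as in Lemma~\ref{tilt} and let $(N_t,A_t)$ be a $\kappa$-walk in $E$. For every $t$ and every $\lambda>1$ there are a system on some $G=\Z_2^n$ and a measure-preserving map $\pi:G\to\{\pm1\}^t$ such that the input $N$ and the output $A$ satisfy
$$
N\le\lambda\,N_t\circ\pi,\qquad A\ge A_t\circ\pi .
$$
\end{lem}

\begin{proof}
For $t=0$ the empty system will do. Take a system as in the statement for some $t$ and $\lambda$, and put $N^+=N_t+b_t$.

Every $\Cov(E)$-valued function on $G$ is a finite sum $\sum_i[f_i]$. Adjoin to the system functions with $\sum_i[f_i]=b_t\circ\pi$, each having the whole dual group as its only block. This adds $b_t\circ\pi$ to both input and output. Functions with no blocks increase only the input. So we can arrange that
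$$
N=\lambda\,N^+\circ\pi,\qquad A\ge A_{t+1}\circ\pi .
$$
Let $F$ be the merged function \eqref{merge}. For each $x\in G$, Lemma~\ref{tilt} gives a function $\phi_x$ for the pair $N(x)$, $\lambda H_t(\pi x)$. Put $\phi(x,y)=\phi_x(F(x,y))$. By \eqref{CLT}, the matrices $\E_y(1\pm\phi(x,y))[F(x,y)]$ converge to the positive definite matrices $\lambda(N^+\pm H_t)(\pi x)$. Fix $L$ so large that
\begin{equation}\label{tilted}
\E_y\big(1\pm\phi(x,y)\big)[F(x,y)]\le\lambda^2(N^+\pm H_t)(\pi x),\qquad x\in G .
\end{equation}

Apply Lemma~\ref{colour} to $U=G\times Y$ and $\phi$. The map $\pi'(x,w)=(\pi x,\vartheta(w))$ from $G\times W$ to $\{\pm1\}^{t+1}$ preserves measure. For each injective affine map $s:U\to W$ define a function on $G\times W$ by
$$
F^s(x,w)=\begin{cases}\big(\omega(s)|W|/|Y|\big)^{1/2}F(x,y)&\text{if }w=s(x,y)\text{ for some }y\in Y,\\ 0&\text{otherwise.}\end{cases}
$$
These functions form the new system. By \eqref{count} and \eqref{tilted} its input is
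\begin{align*}
\sum_s[F^s(x,w)]&=\E_y\Big(|W|\sum_{s:\,s(x,y)=w}\omega(s)\Big)[F(x,y)]\\
&\le(1+\eta)\,\E_y\big(1+\vartheta(w)\phi(x,y)\big)[F(x,y)]\\
&\le(1+\eta)\lambda^2\,N_{t+1}(\pi'(x,w)).
\end{align*}

It remains to choose the blocks. Write $s(x,y)=Qx+Ry+w_0$ with $Q,R$ linear. For $\nu\in W$,
$$
\E_wF^s(x,w)(-1)^{\nu\cdot w}=\big(\omega(s)|Y|/|W|\big)^{1/2}(-1)^{\nu\cdot(Qx+w_0)}F_{R^{\sf T}\nu}(x).
$$
Equip $F^s$ with the pairwise disjoint blocks
$$
B'=(B+Q^{\sf T}\nu)\times\{\nu\},\qquad\nu\in W,\quad B\in\B_{R^{\sf T}\nu}.
$$
The preceding formula shows that
$$
[S_{B'}F^s(x,w)]=\omega(s)\frac{|Y|}{|W|}\,[S_BF_{R^{\sf T}\nu}(x)].
$$
Since $R$ is injective, $R^{\sf T}$ takes each value $\xi\in Y$ exactly $|W|/|Y|$ times. By \eqref{output} the new output is therefore
$$
\sum_s\omega(s)\,A(x)\ge(1-\eta)\,A_{t+1}(\pi'(x,w)).
$$
Divide all the $F^s$ by $(1-\eta)^{1/2}$. This proves the assertion for $t+1$ with $\lambda^2(1+\eta)/(1-\eta)$ in place of $\lambda$, and this number can be made arbitrarily close to $1$.
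\end{proof}

Lemma~\ref{realise} and \eqref{system} show that $\|A_T\|_r\le K\|N_T\|_r$ for every $\kappa$-walk in $E$, with $K$ independent of $E$. By Lemma~\ref{walks}, $X$ has $\Ga_r$. This completes the proof of Theorem~\ref{main}.\hfill$\Box$

\section{LPR property for arbitrary intervals}

\begin{thm}\label{line}
Let $X$ have property $(\alpha)$ and let $2\le p<\infty$. Then $X$ has $\LPR_p$ if and only if it is UMD and has $\Ga_{p/2}$. Consequently, if $X$ has $\LPR_q$ for some $2\le q<\infty$, it has $\LPR_p$ for all $2<p<\infty$.
\end{thm}

\begin{proof}
In view of Theorem~\ref{main} and Lemma~\ref{extrap}, only the sufficiency needs a proof. We use the Whitney decomposition, as in \cite{RdF,PSX}. By symmetry it is enough to treat the left halves $J_j$ of the intervals $I_j$. Let $u_j$ be the left endpoint of $I_j$ and put
$$
I_{jk}=J_j\cap(u_j+2^k,\,u_j+2^{k+1}],\qquad k\in\Z .
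$$
By density we may assume that $\hat f$ vanishes near the points $u_j$, so that the sums below are finite. Apply Bourgain's Littlewood-Paley theorem \cite{Bo86} in the UMD space $\Rad(X)$ to the function $\sum_j\e_je^{-2\pi\ii u_jt}S_{J_j}f(t)$. Together with \eqref{alpha} it gives
$$
\Big\|\sum_j\e_jS_{J_j}f\Big\|_p\le c\,\Big\|\sum_{j,k}\e_j\e_k'S_{I_{jk}}f\Big\|_p\le c\,\Big\|\sum_{j,k}\e_{jk}S_{I_{jk}}f\Big\|_p .
$$
For nonempty $I_{jk}$ we have $2I_{jk}\subseteq I_j\cap[u_j+2^{k-1},u_j+3\cdot2^k]$. Hence $\sum_{j,k}\chi_{2I_{jk}}\le3$, and part iii) of Theorem~\ref{main} applies.
\end{proof}

\begin{rk}
\begin{enumerate}[i)]
\item By Fubini's theorem, $\LPR_q$ and $(\alpha)$ pass from $X$ to $L^q(X)$. So if $X$ has $(\alpha)$ and has the LPR property for one exponent, then $L^q(X)$ has $\LPR_p$ for all $2<p,q<\infty$.

\item Theorem~\ref{main} also applies to spaces without $(\alpha)$, such as the Schatten class $S^4$. By the noncommutative Khintchine inequality \cite{LP}, in this space $\|\sum_i[x_i]\|_\Cov$ is comparable to $\|\sum_ix_i^*x_i\|_{S^2}+\|\sum_ix_ix_i^*\|_{S^2}$. Let \eqref{hyp} hold, put $A=\sum_ka_k$, and let a tilde denote either of the positive linear maps $[x]\mapsto x^*x$ and $[x]\mapsto xx^*$ into $S^2$. Then
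$$
\E\operatorname{tr}\tilde A^2\le2\sum_k\E\operatorname{tr}\Big(\tilde a_k\,\E_k\sum_{l\ge k}\tilde a_l\Big)\le2\,\E\operatorname{tr}(\tilde A\tilde g).
$$
By the Cauchy-Schwarz inequality $S^4$ has $\Ga_2$. Being UMD, it satisfies \eqref{LPR} for well-distributed families and all $2<p<\infty$.
\end{enumerate}
\end{rk}

\section{LPR property for Vilenkin systems}

Let $\m=(m_l)_{l\ge1}$ be any sequence of integers $m_l\ge2$, and let $G_\m=\prod_l\Z_{m_l}$. Put $M_1=1$ and $M_{l+1}=m_lM_l$. We identify an integer $\nu=\sum_l\nu_lM_l$, where $0\le\nu_l<m_l$, with the character
$$
\zeta^\nu=\prod_l\zeta_l^{\nu_l},\qquad\zeta_l(x)=e^{2\pi\ii x_l/m_l}.
$$
For $m_l\equiv2$ this is the Walsh system in Paley's order. Cells are intervals of integers. We say that $X$ has $\LPR_p(\m)$ if \eqref{LPR} holds on $G_\m$ for all finite families of disjoint intervals of nonnegative integers.

\begin{thm}\label{vilenkin}
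Let $X$ be a Banach space and $2\le p<\infty$. The following are equivalent.
\begin{enumerate}[\rm i)]
\item $X$ has $\LPR_p(\m)$ for some $\m$.
\item $X$ is UMD and has $(\alpha)$ and $\Ga_{p/2}$.
\item $X$ has $\LPR_p$ and $(\alpha)$.
\item $X$ has $\LPR_p(\m)$ for every $\m$, with a constant independent of $\m$.
\end{enumerate}
If these conditions hold for one $2\le p<\infty$, they hold for all $2<p<\infty$.
\end{thm}

Conditions ii) and iii) are equivalent by Theorem~\ref{line}, and iv) implies i). The last assertion follows from Lemma~\ref{extrap}. Two implications remain.

\paragraph{Necessity.}
Assume i). For a finite set $\Gamma$ of indices let $\nu(\Gamma)=\sum_{k\in\Gamma}(m_k-1)M_k$. Let $d_k$ denote the martingale differences of the coordinate filtration. Comparison of digits gives Paley's identity
\begin{equation}\label{Paley}
S_{[0,\nu(\Gamma))}\big(\zeta^{\nu(\Gamma)}F\big)=\zeta^{\nu(\Gamma)}\sum_{k\in\Gamma}d_kF .
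\end{equation}
So the differences $d_k$ are unconditional in $L^p(G_\m;X)$.

Group the factors of $G_\m$ into consecutive runs $G_1,\dots,G_n$ of length $q$. Let $\rho_l$ be a function on $G_l$ which takes the values $1$ and $-1$ equally often and vanishes at the remaining point, if $|G_l|$ is odd. Make the substitution $F=f(\rho_1,\dots,\rho_n)$ and let $q\to\infty$. The law of $(\rho_1,\dots,\rho_n)$ tends to that of $n$ fair signs. Hence the differences of Walsh-Paley martingales are unconditional, and $X$ is UMD. By \eqref{RadGauss} and \eqref{subst}, the same limit gives \eqref{block} for blocks on $\Z_2^n$. We have seen in Section~3 that this implies $\Ga_r$.

To prove $(\alpha)$, take vectors $x_{jk}$ and sets $\Gamma_j\subseteq\{1,\dots,n\}$, and put
$$
f=\sum_j\zeta_{n+j}\,\zeta^{\nu(\Gamma_j)}\sum_{k\le n}\zeta_kx_{jk},\qquad I_j=M_{n+j}+[0,\nu(\Gamma_j)).
$$
These intervals are disjoint, and \eqref{Paley} gives $S_{I_j}f=\zeta_{n+j}\zeta^{\nu(\Gamma_j)}\sum_{k\in\Gamma_j}\zeta_kx_{jk}$. The $\zeta_l$ are independent, unimodular and of mean zero. By symmetrisation they are equivalent to a Rademacher sequence in every Banach space. So i) yields
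$$
\Big\|\sum_j\sum_{k\in\Gamma_j}\e_j\e_k'x_{jk}\Big\|_p\le c\,\Big\|\sum_{j,k}\e_j\e_k'x_{jk}\Big\|_p .
$$
Thus the double sum is unconditional, and averaging over signs gives \eqref{alpha}. This proves ii).

\paragraph{Reduction to cells.}
Now assume ii) and iii). We may work on $G=\Z_{m_1}\times\dots\times\Z_{m_n}$, and we decompose the intervals as in \cite{Os}. A single point is a cell. Let $I=[u,v]$ with $u<v$, and let $k_0$ be the highest position at which the digits of $u$ and $v$ differ. Then $I$ is the disjoint union of $\{u\}$, $\{v\}$, one cell of level $k_0$, and the cells
$$
\{\nu:\nu_k>u_k,\ \nu_l=u_l\text{ for }l>k\},\qquad\{\nu:\nu_k<v_k,\ \nu_l=v_l\text{ for }l>k\}
$$
with $k<k_0$. Some of these may be empty. Let $u^j$ be the left endpoint of $I_j$, and let $C_{jk}$ be the cells of the first displayed kind for $I_j$. The functions $\sum_j\e_j\overline{\zeta^{u^j}}S_{C_{jk}}f$, $k\ge1$, are $\Rad(X)$-valued martingale differences. By UMD and $(\alpha)$,
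$$
\Big\|\sum_j\e_j\sum_kS_{C_{jk}}f\Big\|_p\le c\,\Big\|\sum_{j,k}\e_{jk}S_{C_{jk}}f\Big\|_p .
$$
The right endpoints are treated in the same way. It therefore suffices to prove \eqref{block} for disjoint cells on $G$, with a constant independent of $G$.

\paragraph{Transference from the torus.}
We compare $\Z_{m}$ with $\T$ by sampling; a related device is used in \cite{CH}. Since $[x+x']\le2[x]+2[x']$, we may cut each cell in two. So we may assume that in \eqref{cell} the set $J$ is represented modulo $m_k$ by an interval $\tilde J\subseteq(-m_k/2,m_k/2]$.

Let $\Pi:\T^n\to G$ send $z_l$ to the integer nearest to $m_lz_l$, and put $F=f\circ\Pi$. With $\sinc\xi=\sin(\pi\xi)/(\pi\xi)$ we have
$$
\zeta_l^\mu\circ\Pi=\sum_{\tilde\mu\equiv\mu\ ({\rm mod}\ m_l)}\sinc(\tilde\mu/m_l)\,e^{2\pi\ii\tilde\mu z_l},
$$
and the squares of these coefficients sum to $1$. To a cell $C$ of level $k$ attach all cells $\tilde C\subseteq\Z^n$ of level $k$ given by $\tilde J$ and by integers $\tilde\mu_l\equiv\mu_l$, $l>k$. All the resulting cells are disjoint. Write
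$$
S_Cf=\Big(\sum_{i\in\tilde J}f_i\,\zeta_k^i\Big)\prod_{l>k}\zeta_l^{\mu_l},\qquad
h_C(z)=\sum_{i\in\tilde J}\sinc(i/m_k)\,f_i(\Pi z)\,e^{2\pi\ii iz_k},
$$
where the $f_i$ depend on the first $k-1$ coordinates. Then $\sum_{\tilde C}[S_{\tilde C}F]=[h_C]$. Let $b_k$ be the sum of $[h_C]$ over the cells of level $k$. It depends only on $z_1,\dots,z_k$, and by Lemma~\ref{torus}
\begin{equation}\label{bk}
\Big\|\sum_kb_k\Big\|_r\le c\,\|f\|_p^2 .
\end{equation}

Choose a Schwartz function $\varphi$ with $\hat\varphi=1/\sinc$ on $[-1/2,1/2]$. If $x=\Pi z$, then
$$
\sum_{i\in\tilde J}f_i(x)\zeta_k^i(x)=\int_\R\varphi(t)\,h_C\Big(z_1,\dots,z_{k-1},\frac{x_k-t}{m_k}\Big)\,dt .
$$
Let $V_k^\delta$ be the average in the $k$-th variable over $[z_k-\delta,z_k+\delta]$. The point $x_k/m_k$ is within $1/(2m_k)$ of $z_k$. So the Cauchy-Schwarz inequality and the decay of $\varphi$ give
$$
\sum_C[S_Cf]\circ\Pi\le c\sum_{j\ge0}2^{-j}\sum_kV_k^{2^j/m_k}b_k .
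$$
By \eqref{Jensen} and \eqref{bk}, it remains to show that for arbitrary $\delta_k>0$
\begin{equation}\label{averages}
\Big\|\sum_kV_k^{\delta_k}b_k\Big\|_r\le c\,\Big\|\sum_kb_k\Big\|_r .
\end{equation}

Divide the $k$-th circle into $q_k=\max(1,\lfloor1/(2\delta_k)\rfloor)$ equal arcs and rotate them by $\theta\in\T$. Let $\F_k^\theta$ be generated by $z_1,\dots,z_{k-1}$ and the arc containing $z_k$. This is a filtration. The function $\int_\T\E_k^\theta b_k\,d\theta$ is the convolution of $b_k$ in the $k$-th variable with $q_k(1-q_k|t|)_+$. Hence
$$
V_k^{\delta_k}b_k\le4\int_\T\E_k^\theta b_k\,d\theta .
$$
For each $\theta$, the variables $a_k=\E_k^\theta b_k$ and $g=\sum_kb_k$ satisfy \eqref{hyp}. Thus $\Ga_r$ and \eqref{Jensen} give \eqref{averages}, and Theorem~\ref{vilenkin} is proved.\hfill$\Box$

\begin{rk}
Combining Theorem~\ref{vilenkin} with the lattice theorem of \cite{PSX}, we see that a Banach lattice with UMD $2$-concavification has $\LPR_p(\m)$ for $2<p<\infty$, uniformly over all bounded and unbounded $\m$. This contains the lattice theorem of \cite{Ts1} and the scalar inequality of \cite{Ts2} for these exponents. The necessity of $(\alpha)$ accounts for the failure of $\LPR_p(\m)$ in Schatten classes found in \cite{CH}.
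\end{rk}

\end{document}
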